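# Dyson Brownian motion in a non-convex potential: convergence, metastability and the Arrhenius law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of Dyson Brownian motion, for every $\beta\ge1$, in a confining potential that need not be convex, analytic or generic. Every solution of the free Fokker–Planck equation converges, and we characterize the potentials for which the limit is always the equilibrium measure. The mean-field limit holds uniformly up to times $e^{o(N)}$. At times $e^{\beta N\tau}$ the spectrum has a second deterministic limit, which is the unique solution of a new evolution problem in $\tau$. The inverse spectral gap and the mixing time are both $e^{\beta N\tau_*+o(N)}$, where $\tau_*$ is the largest barrier of the equilibrium effective potential.

## 1. Introduction

Fix $\beta\ge1$ and a potential satisfying, for some $c,C>0$,
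$$V\in C^2(\mathbb R),\qquad \inf V''>-\infty,\qquad xV'(x)\ge cx^2-C. \tag{V}$$
Every confining polynomial is allowed. On $\Delta_N=\{\lambda_1<\dots<\lambda_N\}$ consider
$$d\lambda_i=\sqrt{\tfrac2{\beta N}}\,dB_i+\Big(\frac1N\sum_{j\ne i}\frac1{\lambda_i-\lambda_j}-V'(\lambda_i)\Big)dt. \tag{1}$$
For $\beta=1,2$ these are the eigenvalues of a matrix Langevin diffusion. The invariant law $\Pi$ is the $\beta$-ensemble, with density proportional to
$$w(\lambda)=\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_ie^{-\beta NV(\lambda_i)}.$$

Write $\mu^\lambda=\frac1N\sum_i\delta_{\lambda_i}$ and $\mu^N_t=\mu^{\lambda(t)}$. Let $F_\mu$ be the distribution function of $\mu$, let $d_K(\mu,\nu)=\|F_\mu-F_\nu\|_\infty$, and let $d_W$ be the 1-Wasserstein distance.

The mean-field limit of (1) is the free Fokker–Planck equation $\partial_t\mu+\partial_x(\mu(H\mu-V'))=0$, where $H\mu(x)=\mathrm{p.v.}\int\frac{\mu(dy)}{x-y}$. A *solution* is a weakly continuous family of probability measures, with supports bounded on bounded time intervals, such that for smooth $\varphi$
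$$\frac d{dt}\int\varphi\,d\mu_t=A_{\varphi'}(\mu_t),\qquad A_\psi(\mu)=\frac12\iint\frac{\psi(x)-\psi(y)}{x-y}\,d\mu\,d\mu-\int V'\psi\,d\mu. \tag{2}$$
The quotient equals $\psi'(x)$ on the diagonal. A probability measure is *stationary* if $A_\psi(\mu)=0$ for all $\psi\in C_c^\infty$. One stationary measure is the equilibrium measure $\mu_V$, the minimizer of
$$\mathcal I(\mu)=\int V\,d\mu-\frac12\iint\log|x-y|\,d\mu\,d\mu.$$

### Previous results

Bertucci, Debbah, Lasry and Lions [BDLL, BLL] characterize the limit of (1) on bounded time intervals by a comparison principle, which they call spectral dominance. For long times the following is known.

- Li, Li and Xie [LLX] proved $\mu_t\to\mu_V$ for convex $V$ and asked what happens for general potentials.
- Biane and Speicher [BS, §7.1] showed that convergence to $\mu_V$ can fail for potentials with deep wells.
- Donati-Martin, Groux and Maïda [DGM] proved convergence for the quartic double well in its one-cut range, by showing that the stationary measure is unique. For general $V$ their argument gives a stationary accumulation point. Mustapha [M] obtained rates for weakly non-convex quartics.
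- For (1) itself, uniform-in-time propagation of chaos [GLM] and Poincaré inequalities [CL] are known under uniformly convex confinement.

To my knowledge, convergence for general potentials, the dynamics at exponential times, and the exponential order of the spectral gap were all open.

### New results

The *effective potential* of $\mu$ is $U_\mu(x)=V(x)-\int\log|x-y|\,\mu(dy)$. Define
$$\tau_*=\sup_{a\le s\le b}\Big(U_{\mu_V}(s)-\max\{U_{\mu_V}(a),U_{\mu_V}(b)\}\Big)\in[0,\infty).$$
Thus $\tau_*=0$ exactly when $U_{\mu_V}$ is first non-increasing and then non-decreasing.

**Theorem 1 (the mean-field flow).**

(a) Each compactly supported $\mu_0$ has a unique solution of (2). The distance $d_K$ between two solutions is non-increasing.

(b) Every solution converges in $d_K$ to a stationary measure $\mu_\infty$.

(c) One has $\mu_\infty=\mu_V$ for every $\mu_0$ if and only if $\tau_*=0$.

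Call $x$ a *$\tau$-minimum* of a continuous function $U$ if $U(y)\ge U(x)$ for every $y$ such that $U<U(x)+\tau$ on the segment between $x$ and $y$. Let $S_\tau$ be the set of stationary $\mu$ whose support consists of $\tau$-minima of $U_\mu$. In particular, $S_0$ is the set of all stationary measures.

**Definition.** A *slow flow* is a weakly continuous path $(\nu_\tau)_{\tau\ge0}$ with $\nu_\tau\in S_\tau$ that obeys the following rule whenever $[p,q]\cap\operatorname{supp}\nu_\tau=\emptyset$.

- If $U_{\nu_\tau}(q)-U_{\nu_\tau}(p)>\tau$, then $F_{\nu_\sigma}(q)\ge F_{\nu_\tau}(q)$ for all $\sigma>\tau$ close to $\tau$.
- If $U_{\nu_\tau}(p)-U_{\nu_\tau}(q)>\tau$, then $F_{\nu_\sigma}(p)\le F_{\nu_\tau}(p)$ for all $\sigma>\tau$ close to $\tau$.

So barriers lower than $\tau$ hold back no mass, and no mass crosses a barrier higher than $\tau$. The barriers themselves change as the mass moves.

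**Theorem 2 (all time scales).** Each stationary measure is the starting point of a unique slow flow. The distance $d_K$ between two slow flows is non-increasing, and $\nu_\tau=\mu_V$ for $\tau\ge\tau_*$.

Let the initial configurations of (1) lie in a fixed bounded interval, with $\mu_0^N\to\mu_0$. Let $(\nu_\tau)$ be the slow flow started at $\mu_\infty$. Then for every $K<\infty$, in probability,
$$\sup_{0\le t\le N}d_W(\mu^N_t,\mu_t)\to0,\qquad \sup_{0\le\tau\le K}d_K\big(\mu^N_{Ne^{\beta N\tau}},\nu_\tau\big)\to0.$$
In particular, $\sup_{t\le t_N}d_W(\mu^N_t,\mu_t)\to0$ whenever $\log t_N=o(N)$.

Let $\gamma_N$ be the spectral gap of (1) in $L^2(\Pi)$. Let $t_{\rm mix}$ be the first time $t\ge1$ at which the law of $\lambda(t)$ is within $1/4$ of $\Pi$ in total variation for all starting points in $[-R,R]^N$. Here $R$ is any sufficiently large constant.

**Theorem 3 (Arrhenius law).**
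$$\lim_{N\to\infty}\frac{\log(1/\gamma_N)}{\beta N}=\lim_{N\to\infty}\frac{\log t_{\rm mix}}{\beta N}=\tau_*.$$

Nothing is assumed about $\mu_V$. It may be critical or have infinitely many cuts.

**Example.** In our normalization the potential of [DGM] is $V=x^4/8+cx^2/4$. For $c\ge-2$ one has $\tau_*=0$, which recovers their theorem. For $c=-2\cosh\theta<-2$, one has $|U_{\mu_V}'(x)|=\frac12|x|\sqrt{(x^2+c)^2-4}$ in the gap of the support. Hence $\tau_*=(\sinh2\theta-2\theta)/4$.

**Method.** We use spectral dominance after shifting the *indices* of the particles. This preserves order in any potential, and the unmatched particles supply a strict margin. In the limit it gives a contraction in $d_K$. This is an instance of the Crandall–Tartar principle [CT], which [BDLL] applied to translations in space. The other main tools are a contact lemma for stationary measures (Section 4), a moving-particle inequality for the logarithmic interaction (Section 6), and a correlation argument for the gap (Section 8).

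One-eigenvalue tunnelling is a familiar heuristic in physics [D]. The quantity $\tau_*$ is the critical depth of [HKS], computed for the effective potential. That theory concerns a fixed dimension, whereas here a number of particles of order $N$ may tunnel.

## 2. Preliminaries

"With high probability" (w.h.p.) means with probability tending to one, uniformly over the initial configurations under consideration. We often use that $d_K\le C\sqrt{d_W}$ when one of the two measures has a bounded density. A function on $\Delta_N$ is *increasing* if it is non-decreasing for the coordinatewise order. We write $\|\cdot\|$ for the norm of $L^2(\Pi)$.

We use four standard facts.

**(F1)** Equation (1) has a unique strong solution, which stays in $\Delta_N$. For bounded convergent initial data, $(\mu_t^N)_{t\le T}$ is tight and its limit points satisfy (2) for $\varphi\in C_c^\infty$ [LLX, Theorem 1.1]. The semigroup $P_t$, with generator $\mathcal L$, is symmetric in $L^2(\Pi)$. Its Dirichlet form is
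$$\mathcal E(g)=\int\Gamma(g)\,d\Pi,\qquad \Gamma(g)=\frac{|\nabla g|^2}{\beta N}.$$
Since the boundary is never reached, $C_c^\infty(\Delta_N)$ is a form core.

**(F2)** Under $\Pi$, the measure $\mu^\lambda$ satisfies a large deviation principle with speed $\beta N^2$ and good rate function $\mathcal I-\mathcal I(\mu_V)$. Also $\log\int w=-\beta N^2(\mathcal I(\mu_V)+o(1))$, and $\mu_V$ is carried by the set where $U_{\mu_V}$ is minimal [AGZ, §2.6]. A non-zero difference of compactly supported probability measures of finite energy has positive logarithmic energy [ST, Lemma I.1.8].

**(F3)** For bounded $h$,
$$(P_1h(x))^2\le e^{CN|x-y|^2}P_1h^2(y),\qquad |P_1h(x)-P_1h(y)|\le C\sqrt N\,\|h\|_\infty|x-y|.$$
These are Wang's Harnack inequality and the associated gradient bound [W, ATW]. The coupling proof applies here. The drift is one-sided Lipschitz uniformly in $N$, so an extra drift of size $C|x-y|$ joins two solutions by time 1, and Girsanov's theorem gives both bounds.

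**(F4)** Suppose probability densities $p,p'$ on $\mathbb R^n$ satisfy $p(x\vee y)p'(x\wedge y)\ge p(x)p'(y)$. Then $p$ stochastically dominates $p'$ (Holley–Preston). If the inequality holds with $p'=p$, increasing functions are non-negatively correlated under $p$ (FKG). See [KR].

The next lemma is the spectral dominance principle of [Ś, BDLL].

**Lemma 2.1.** Let $x(t),y(t)\in\Delta_k$ solve (1) with $k$ particles and the same Brownian motions, with the terms $-V'$ replaced by continuous processes $a_i(t)$ and $b_i(t)$ respectively. Suppose $x(0)\le y(0)$. Suppose also that, up to time $T$, we have $a_i<b_i$ whenever $x\le y$ and $x_i=y_i$. Then $x\le y$ up to time $T$.

*Proof.* Each $y_i-x_i$ is $C^1$. If $x\le y$ and $x_i=y_i$, then $1/(x_i-x_j)\le1/(y_i-y_j)$ for all $j\ne i$. Hence $(y_i-x_i)'>0$ at such a time. ∎

Take two solutions of (1) and apply the lemma to $x_i$ and $y_i+\varepsilon e^{Lt}$, where $L>-\inf V''$. Letting $\varepsilon\to0$ shows that $P_t$ preserves increasing functions.

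**Lemma 2.2.** Let $m_2(\lambda)=\frac1N\sum\lambda_i^2$ and $\psi\in C_c^\infty$. For all $g$ in the form domain,
$$\int m_2\,g^2\,d\Pi\le C\|g\|^2+C\mathcal E(g), \tag{3}$$
$$\int A_\psi(\mu^\lambda)^2g^2\,d\Pi\le \frac{C_\psi}N\|g\|^2+\frac{C_\psi}{N^2}\mathcal E(g). \tag{4}$$
If $\lambda(0)\in[-R,R]^N$ and $f_t$ is the density of $\lambda(t)$ with respect to $\Pi$, then
$$\|f_1\|\le e^{C_RN^2},\qquad\int_1^\infty\mathcal E(\sqrt{f_t})\,dt\le C_RN^2. \tag{5}$$

*Proof.* We have $\mathcal Lm_2\le C-cm_2$ and $\Gamma(m_2)\le4m_2/N^2$. Multiply the first inequality by $g^2$, integrate by parts and use Cauchy–Schwarz. This gives (3).

Let $\varphi'=\psi$, $\Phi=\int\varphi\,d\mu^\lambda$ and $a=A_\psi(\mu^\lambda)$. Then $a$ is bounded, $\mathcal L\Phi=a+O(1/N)$, and $\Gamma(\Phi)+\Gamma(a)\le C/N^2$. The identity $\int g^2a\,\mathcal L\Phi\,d\Pi=-\mathcal E(g^2a,\Phi)$ yields
$$\|ag\|^2\le \frac CN\|g\|^2+\frac CN\|ag\|\,\mathcal E(g)^{1/2},$$
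which gives (4).

By (3) with $g=1$, we have $\Pi(m_2\le2C)\ge\frac12$. Integrating the Harnack inequality over $y$ in this set gives $|P_1h(\lambda(0))|\le e^{C_RN^2}\|h\|$. This is the bound on $f_1$. Finally, entropy dissipation gives
$$4\int_1^\infty\mathcal E(\sqrt{f_t})\,dt\le\int f_1\log f_1\,d\Pi\le\log\|f_1\|^2.\qquad∎$$

To build comparison processes we use the following bound. If a non-zero bounded Lipschitz function $g$ vanishes outside an open set $O\subset\Delta_N$, then
$$\sup_x\mathbb P_x\big(\lambda(t)\in O\text{ for all }t\le T\big)\ge\exp\big(-T\mathcal E(g)/\|g\|^2\big). \tag{6}$$
Indeed, the left side is the $L^\infty$ operator norm of the killed semigroup. By symmetry and interpolation it bounds the $L^2$ operator norm, which is at least the right side.

The *$k$-particle system in $W$* is (1) with $k\le N$ particles and potential $W$, keeping the coefficients $1/N$ and $\sqrt{2/(\beta N)}$. It is a time change of an equation of type (1), so (F1) and (6) apply to it.

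**Lemma 2.3.** Let $W$ satisfy (V) and let $J=[p,q]$. Let $E$ be the set of points of $J$ within distance $r>0$ of an endpoint, and let $I\subset J\setminus E$ be an interval. Put
$$\theta=(2e|J|/|I|)^{\beta k}\exp\big(-\beta N(\inf_EW-\sup_IW)\big).$$
If $T\ge1$ and $TN\theta\to0$, there are starting points from which the $k$-particle system in $W$ stays in $(p,q)^k$ up to time $T$ w.h.p.

*Proof.* Condition the invariant law on all particles lying in $J$, and label the particles at random. For every $z$, the average of $\log|y-z|$ over $y\in I$ is at least $\log(|I|/2e)$. By Jensen's inequality, the conditional density of one particle given the others is therefore at most $\theta/|I|$ on $E$. So some particle lies in $E$ with probability at most $CN\theta$.

Apply (6) to $g=\prod_i\min\{1,\operatorname{dist}(\lambda_i,J^c)/r\}$. It satisfies $\mathcal E(g)/\|g\|^2\le CN\theta$. ∎

**Corollary 2.4.** For all $R,K$ there is $R'$ such that, starting in $[-R,R]^N$, the solution of (1) stays in $[-R',R']^N$ up to time $e^{\beta NK}$ w.h.p.

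*Proof.* Fix $A>8(K+\log(8e))$, and then $p>R$ such that $V'>A$ on $J=[p,p+1]$. Take $W=A(x-p-\frac12)^2$, $k=N$, $r=\frac18$, and let $I$ be the middle quarter of $J$. Then $\inf_EW-\sup_IW=A/8$, so Lemma 2.3 applies. Since $-V'<-W'$ on $J$, Lemma 2.1 keeps $\lambda$ below this auxiliary system. The lower bound is symmetric. ∎

## 3. The mean-field flow

For $z=x+i\eta$ with $\eta>0$, put $G_\mu(z)=\int\frac{\mu(dy)}{z-y}$. Let $p_\eta$ be the Poisson kernel, $F^\eta=p_\eta*F_\mu$ and $\rho^\eta=p_\eta*\mu$. Then
$$\operatorname{Im}G_\mu=-\pi\rho^\eta,\qquad \operatorname{Re}G_\mu=-\pi\partial_\eta F^\eta=\mathrm{p.v.}\int\frac{F^\eta(x)-F^\eta(y)}{(x-y)^2}\,dy. \tag{7}$$

**Lemma 3.1.** Stationary measures have uniformly bounded supports and uniformly bounded continuous densities. For each of them, $U_\mu\in C^1$ and $U_\mu'=0$ on $\operatorname{supp}\mu$.

*Proof.* Let $X$ be a smooth bounded odd function with $0\le X'\le1$. Put $\psi=X|X|^n$ and $M_n=\int|X|^nd\mu$. The identity $A_\psi(\mu)=0$ extends to this $\psi$ by a cutoff, because $V'\psi\ge0$ near infinity.

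We have $V'\psi\ge(cX^2-C)|X|^n$. The difference quotient of $\psi$ is at most $\sum_{j=0}^n|X(x)|^j|X(y)|^{n-j}$. Hence
$$M_{n+2}\le C'\sum_{j=0}^nM_jM_{n-j},\qquad M_0=1,\qquad M_1\le\sqrt{M_2}.$$
Comparison with the Catalan recursion gives $M_n\le(4\sqrt{C'})^n$. Letting $X$ tend to the identity bounds the support.

We may now take $\psi(y)=1/(z-y)$. This gives $G_\mu^2=2\int V'(y)\,\mu(dy)/(z-y)$, that is,
$$(G_\mu(z)-V'(x))^2=V'(x)^2+2\int\frac{V'(y)-V'(x)}{z-y}\,\mu(dy).$$
The integrand is bounded for bounded $x$. So $G_\mu$, and hence the density $\rho$, is bounded uniformly in $\mu$.

By dominated convergence the right side extends continuously to $\eta=0$, where it is real. Its continuous square root $G_\mu-V'$ then also extends continuously. This is clear at zeros, and near any other boundary point the root follows a single branch. The boundary value is $-U_\mu'-i\pi\rho$. Its square is real, so $\rho\,U_\mu'=0$. ∎

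It follows that $S_0$ is compact. On $S_0$, weak convergence implies convergence in $d_K$ and locally uniform convergence of $U_\mu$. Failing to be a $\tau$-minimum is an open condition on $(x,\tau,U)$. Therefore
$$\mathcal S_K=\{(\tau,\nu):0\le\tau\le K,\ \nu\in S_\tau\}\quad\text{is compact.} \tag{8}$$

**Proof of Theorem 1(a).** Existence follows from (F1) and Corollary 2.4. The corollary also bounds the supports uniformly in time.

Consider two solutions supported in $[-R,R]$ on a given time interval. Modify $V'$ outside $[-R,R]$ so that it is globally $L$-Lipschitz. Testing (2) with $\log(z-y)$ and taking imaginary parts gives
$$\partial_tF^\eta=-\rho^\eta\,(\operatorname{Re}G-V'(x))+\mathcal R,\qquad \mathcal R=\int(V'(y)-V'(x))\,p_\eta(x-y)\,\mu_t(dy).$$
Since $u^2p_\eta(u)\le\eta$, Cauchy–Schwarz gives, for every $\kappa>0$,
$$|\mathcal R|\le L\sqrt{\eta\rho^\eta}\le\kappa\rho^\eta+L^2\eta/\kappa.$$

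Let $D^\eta=F_1^\eta-F_2^\eta$ and $M=\sup_xD^\eta$. The function $M$ is Lipschitz in $t$. If $M>0$, it is attained at a point $x$ where $\rho_1^\eta=\rho_2^\eta$. At this point use (7), keeping only $|x-y|>a:=2R/M$. Since $\|D^\eta\|_{L^1}\le2R$,
$$\operatorname{Re}(G_1-G_2)\ge\frac{2M}a-\frac{2R}{a^2}=\frac{M^2}{2R}.$$
So $M'\le2L^2\eta/\kappa$ at almost every time at which $M^2\ge4R\kappa$. Hence
$$M(t)\le\max\{\sup(F_1-F_2)|_{t=0},\,2\sqrt{R\kappa}\}+2L^2\eta t/\kappa.$$
Let $\eta\to0$ and then $\kappa\to0$, and exchange the two solutions. This proves the contraction and uniqueness. By (F1), $\mu_t^N\to\mu_t$ in probability, uniformly on bounded time intervals. ∎

**Proof of Theorem 1(b).** Apply (4) to $g=\sqrt{f_t}$, integrate over $[1,T]$, and use (5). Letting $N\to\infty$ and then $T\to\infty$ gives $\int_1^\infty A_\psi(\mu_t)^2dt<\infty$.

So there is a sequence $t_n\to\infty$ along which $A_\psi(\mu_{t_n})\to0$ for a countable dense family of $\psi$. A subsequence converges weakly to a stationary measure $\mu_\infty$. This measure has a bounded density, so the subsequence converges in $d_K$. By (a), $d_K(\mu_t,\mu_\infty)$ is non-increasing. It therefore tends to zero. ∎

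## 4. Uniqueness of the slow flow

**Lemma 4.1 (contact).** Let $\mu_1,\mu_2\in S_\tau$, and write $U_j=U_{\mu_j}$. Suppose $D=F_{\mu_1}-F_{\mu_2}$ has maximum $M>0$, and let $[a,b]$ be a connected component of $\{D=M\}$.

(i) We have $a<b$, $a\in\operatorname{supp}\mu_1$, $b\in\operatorname{supp}\mu_2$ and $U_2'(a)>0$. Neither measure charges $[a,b]$.

(ii) There is $q\in(a,b)$ with $U_2(q)>U_2(a)+\tau$. If $\tau>0$, it can be chosen so that $[a,q]$ contains no $\tau$-minimum of $U_2$.

*Proof.* If $D(x)=M$, then (7) and Lemma 3.1 give
$$(U_2-U_1)'(x)=\lim_{\eta\downarrow0}\int\frac{D(x)-D(y)}{(x-y)^2+\eta^2}\,dy>0. \tag{9}$$
So no point of $[a,b]$ lies in both supports. The two measures agree on $[a,b]$, and hence both vanish there.

If $a\notin\operatorname{supp}\mu_1$, then $D$ is non-increasing near $a$, and the component extends to the left of $a$. Thus $a\in\operatorname{supp}\mu_1$. Similarly $b\in\operatorname{supp}\mu_2$, so $a<b$. Since $U_1'(a)=0$, (9) gives $U_2'(a)>0$. This proves (i), and also (ii) when $\tau=0$.

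Let $\tau>0$, and let $y$ be the first $\tau$-minimum of $U_2$ in $[a,b]$. It exists because $b$ is one, and $y>a$ because $U_2'(a)\ne0$.

Suppose that $U_1<U_1(a)+\tau$ on $[a,y]$. Since $a$ is a $\tau$-minimum of $U_1$, we get $U_1(y)\ge U_1(a)$. By (9), $U_2(y)>U_2(a)$, and
$$U_2(s)-U_2(y)\le U_1(s)-U_1(y)<\tau\qquad(a\le s\le y).$$
This contradicts the fact that $y$ is a $\tau$-minimum of $U_2$.

Hence $U_1(q)\ge U_1(a)+\tau$ for some $q\in(a,y]$. By (9), $U_2(q)>U_2(a)+\tau$. Decrease $q$ slightly to get $q<y$. ∎

**Proposition 4.2.** The distance $d_K$ between two slow flows is non-increasing.

*Proof.* Let $F_1^\tau,F_2^\tau$ be their distribution functions. The function $M(\tau)=\max(F_1^\tau-F_2^\tau)$ is continuous and non-negative. It suffices to show that if $\tau>0$ and $M(\tau)>0$, then $M(\sigma)\le M(\tau)$ for all $\sigma>\tau$ close to $\tau$.

Take $[a,b]$ and $q$ from Lemma 4.1. For some $\delta>0$, the interval $[a-\delta,q]$ contains no $\tau$-minimum of $U_2$. By the openness noted before (8), the second flow has no mass in this interval for $\sigma$ close to $\tau$. The slow flow rule on $[a,q]$ then gives
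$$F_2^\sigma\ge F_2^\sigma(q)\ge F_2^\tau(q)=F_2^\tau(a)\quad\text{on }[a-\delta,\infty).$$
Reflecting the line and exchanging the flows gives, after decreasing $\delta$,
$$F_1^\sigma\le F_1^\tau(b)=F_1^\tau(a)\quad\text{on }(-\infty,b+\delta].$$
So $F_1^\sigma-F_2^\sigma\le M(\tau)$ on $(a-\delta,b+\delta)$.

Finitely many such intervals cover the compact set where the maximum is attained. Outside them the inequality is uniformly strict at time $\tau$, and it persists by continuity. ∎

**Corollary 4.3.** If $\tau\ge\tau_*$, then $S_\tau=\{\mu_V\}$.

*Proof.* The support of $\mu_V$ consists of global minima of $U_{\mu_V}$, so $\mu_V\in S_\tau$. Let $\mu_1$ be another element, and put $\mu_2=\mu_V$. After a reflection, Lemma 4.1 applies. Since $b$ is a global minimum of $U_2$, we get $U_2(q)-\max\{U_2(a),U_2(b)\}>\tau$. Thus $\tau<\tau_*$. ∎

## 5. High barriers are not crossed

**Lemma 5.1.** Let $\nu$ be stationary, let $[p,q]\cap\operatorname{supp}\nu=\emptyset$, and suppose $U_\nu(q)-U_\nu(p)>\tau\ge0$. There are $\varepsilon,h>0$ such that w.h.p.
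$$F_{\mu^N_t}(q)\ge F_{\mu^N_0}(p)$$
for all $t\le e^{\beta N(\tau+h)}$ that satisfy $\sup_{s\le t}d_K(\mu_s^N,\nu)\le\varepsilon$.

*Proof.* Choose $r_0>0$ such that $[p-r_0,q+r_0]$ misses the support. Choose $\kappa,h>0$ and $W$ satisfying (V) such that
$$W'\le U_\nu'-\kappa\ \text{ on }[p,q],\qquad \min\{W(p),W(q)\}>\min_{[p,q]}W+\tau+2h.$$
To obtain $W$ on $[p,q]$, add to $U_\nu(x)-\kappa x$ a non-increasing function that is large at $p$ and vanishes outside a small neighbourhood of $p$.

Let $n=NF_{\mu_0^N}(p)$, which we may assume positive, and let $k=\min\{n,\lceil3\varepsilon N\rceil\}$. For small $\varepsilon$, Lemma 2.3 provides a $k$-particle system $\xi$ in $W$ that stays in $(p,q)$ up to time $e^{\beta N(\tau+h)}$ w.h.p. Drive it by the Brownian motions of the block $(\lambda_{n-k+1},\dots,\lambda_n)$. Initially the block lies below $\xi$.

As long as $d_K(\mu^N_t,\nu)\le\varepsilon$, every particle with index at most $n-k$ lies in $(-\infty,p-r_0]$. Particles with index greater than $n$ push the block to the left. Put $O=\mathbb R\setminus(p-r_0,q+r_0]$. At a contact point $x\in(p,q)$, the drift from $V$ and from the particles outside the block is therefore at most
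$$\int_O\frac{\mu^N_t(dy)}{x-y}+\frac k{Nr_0}-V'(x)\le-U_\nu'(x)+\frac{C\varepsilon}{r_0}.$$
For small $\varepsilon$ this is less than $-W'(x)$. Lemma 2.1 gives $\lambda_n(t)\le\xi_k(t)<q$. ∎

The next result says that a state in $S_\tau$ persists strictly beyond the time scale $e^{\beta N\tau}$.

**Proposition 5.2.** Let $\tau\ge0$, $\nu\in S_\tau$ and $0<\varepsilon<1/5$. There is $h>0$ such that, if $d_K(\mu_0^N,\nu)\le\varepsilon$, then w.h.p.
$$d_K(\mu_t^N,\nu)\le5\varepsilon\quad\text{for all }t\le e^{\beta N(\tau+h)}.$$

*Proof.* **Step 1: deepening the wells.** For every small $\kappa>0$ we construct:

- a potential $\tilde V$ satisfying (V), with $\|\tilde V'-V'\|_\infty\le\kappa$;
- a probability measure $\tilde\nu$ with bounded density and $d_K(\tilde\nu,\nu)\le\kappa$;
- disjoint compact intervals $J_1,\dots,J_m$ of positive $\tilde\nu$-mass, whose interiors cover $\operatorname{supp}\tilde\nu$. Their union has diameter at most $\ell$, where $\ell$ does not depend on $\kappa$.

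The effective potential $\tilde U$ of $\tilde\nu$ in $\tilde V$ will satisfy, for some constants $c_j$,
$$\tilde U=c_j\text{ on }J_j\cap\operatorname{supp}\tilde\nu,\qquad\tilde U\ge c_j\text{ on }J_j,\qquad\tilde U>c_j+\tau\text{ on }\partial J_j. \tag{10}$$

Suppose $\tau>0$. For $x\in\operatorname{supp}\nu$, let $O_x$ be the component of $\{U_\nu<U_\nu(x)+\tau\}$ containing $x$. It is bounded, and $x$ minimizes $U_\nu$ on it. If $O_x$ meets $O_y$ and $U_\nu(x)\le U_\nu(y)$, then $O_x\subset O_y$. It follows that $U_\nu(x)=U_\nu(y)$ and $O_x=O_y$.

By compactness there are only finitely many such intervals, and their endpoints are outside the support. Take $\tilde\nu=\nu$. Add to $V$ a small non-negative function in $C_c^\infty$ that vanishes on the support and is positive at these endpoints. Shrinking the intervals slightly gives (10).

Suppose $\tau=0$. Let $\tilde\nu$ be the convolution of $\nu$ with a smooth mollifier supported in $[-r,r]$. Let the $J_j$ be the components of the closed $2r$-neighbourhood of $\operatorname{supp}\nu$. Then $U_{\tilde\nu}\in C^2$, and by Lemma 3.1, $\sup_{\cup J_j}|U_{\tilde\nu}'|\to0$ as $r\to0$.

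For small $r$, we can therefore add to $V'$ a function in $C_c^1$ of sup norm at most $\kappa$ with the following effect. On each $J_j$, the derivative $\tilde U'$ is negative at distance less than $r$ from the left endpoint, positive at distance less than $r$ from the right endpoint, and zero in between. This gives (10).

Now fix $\kappa<\min\{\varepsilon/2,\varepsilon/\ell\}$.

**Step 2: a long-lived comparison system.** Choose integers $n_j=N\tilde\nu(J_j)+O(1)$ with sum $N$. Let $\Omega$ be the set of configurations with $n_j$ particles in $J_j$ for every $j$. Tildes refer to the potential $\tilde V$.

Sample $n_j$ independent points from $\tilde\nu(\cdot\mid J_j)$ for each $j$, and apply Jensen's inequality. This gives
$$\log\int_\Omega\tilde w\ge-\beta N^2\tilde{\mathcal I}(\tilde\nu)-O(N\log N).$$
If $\mu\ne\tilde\nu$ has finite energy and gives each $J_j$ the same mass as $\tilde\nu$, then by (10)
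$$\tilde{\mathcal I}(\mu)-\tilde{\mathcal I}(\tilde\nu)=\int\tilde U\,d(\mu-\tilde\nu)-\frac12\iint\log|x-y|\,d(\mu-\tilde\nu)^{\otimes2}>0.$$
So (F2) and compactness give, for every $\eta>0$ and large $N$,
$$\tilde\Pi\big(d_W(\mu^\lambda,\tilde\nu)\ge\eta\mid\Omega\big)\le e^{-c_\eta N^2}. \tag{11}$$

Choose $h>0$, neighbourhoods $E_j$ of $\partial J_j$ in $J_j$, and intervals $I_j\subset J_j$, such that $\inf_{E_j}\tilde U-\sup_{I_j}\tilde U>\tau+3h$. Given the set $\zeta$ of all other particles, a randomly chosen particle in $J_j$ has density proportional to $e^{-\beta N\tilde U_\zeta}$, where
$$\tilde U_\zeta(x)=\tilde V(x)-\frac1N\sum_{z\in\zeta}\log|x-z|.$$

Suppose the empirical measure of $\zeta$ is close enough to $\tilde\nu$. Truncating the logarithm shows that $\tilde U_\zeta\ge\tilde U-h/2$ on $E_j$. The averages of $\tilde U_\zeta$ and $\tilde U$ over $I_j$ differ by at most $h/2$, because the averaged kernel is continuous. Jensen's inequality and (11) now give
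$$\tilde\Pi\Big(\text{some particle lies in }\bigcup_jE_j\ \Big|\ \Omega\Big)\le CNe^{-\beta N(\tau+2h)}.$$

Choose $\eta$ so that $d_W(\mu,\tilde\nu)\le2\eta$ implies $d_K(\mu,\tilde\nu)\le\varepsilon/2$. Put
$$g=\mathbf 1_\Omega\ \vartheta\big(d_W(\mu^\lambda,\tilde\nu)\big)\prod_i\chi(\lambda_i).$$
Here $\vartheta$ and $\chi$ are Lipschitz cutoffs with values in $[0,1]$. We take $\vartheta=1$ on $[0,\eta]$ and $\vartheta=0$ on $[2\eta,\infty)$. We take $\chi=1$ on $J_j\setminus E_j$ and $\chi=0$ on $\partial J_j$.

The function $g$ is Lipschitz, and its Rayleigh quotient is at most $CNe^{-\beta N(\tau+2h)}$. By (6), there is an $N$-particle system $\xi$ in $\tilde V$ that w.h.p. stays in $\bigcup J_j$ and satisfies $d_K(\mu^{\xi(t)},\nu)\le\varepsilon$ up to time $e^{\beta N(\tau+h)}$.

**Step 3: shifting the indices.** Let $k=\lceil3\varepsilon N\rceil$. Drive $\xi_{i+k}$ and $\lambda_i$ by the same Brownian motion, for $i\le N-k$. The initial empirical measures are within $2\varepsilon$ in $d_K$, so $\lambda_i(0)\le\xi_{i+k}(0)$.

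The top $k$ particles of $\lambda$ push the others to the left. The bottom $k$ particles of $\xi$ push the others to the right, with force at least $k/(N\ell)>\kappa$. Lemma 2.1 therefore preserves $\lambda_i\le\xi_{i+k}$. Hence w.h.p., up to time $e^{\beta N(\tau+h)}$,
$$F_{\mu_t^N}\ge F_{\mu^{\xi(t)}}-k/N\ge F_\nu-5\varepsilon.$$
A second coupling, with the opposite shift, gives the upper bound w.h.p. ∎

## 6. Low barriers are crossed

A tunnelling particle cannot pass the particles in its way, and weak convergence says nothing about how these are clustered. We move them one at a time instead, and use convexity to cancel the singular part of the energy cost. The use of a moving-particle inequality together with entropy production follows the pattern of [GPV].

In this section configurations are finite sets. We write $\lambda-x+y$ for the configuration obtained by removing $x$ and adding $y$.

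**Lemma 6.1.** Let $\mu$ be stationary, $U=U_\mu$ and $\delta>0$. Let $I$ be a compact interval of positive length, contained in an interval $J$ (possibly $J=\mathbb R$). Put
$$\Theta=\sup_IU+\sup\{U(s)-U(a)-U(b):a\le s\le b\text{ in }J\}.$$
There is $\varepsilon>0$ such that the following holds for large $N$. Each $\lambda$ in $\mathcal G=\{d_W(\mu^\lambda,\mu)<\varepsilon\}$ has an associated set $I_\lambda\subset I$ with $|I_\lambda|\ge|I|/2$, and for all $g$
$$\int_{\mathcal G}\Pi(d\lambda)\int_{I_\lambda}dy\sum_{x\in\lambda\cap J}\big(g(\lambda-x+y)-g(\lambda)\big)^2\le e^{\beta N(\Theta+6\delta)}\mathcal E(g). \tag{12}$$
If $E\subset J$ and $\inf_EU\ge\sup_IU+4\delta$, then also
$$\int_{\mathcal G\cap\{\lambda\cap E\ne\emptyset\}}g^2\,d\Pi\le o(1)\|g\|^2+e^{\beta N(\Theta+7\delta)}\mathcal E(g). \tag{13}$$

*Proof.* Define $w$ by the same formula for any number of points, keeping $N$ fixed. Then
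$$w(\zeta+s)=w(\zeta)e^{-\beta NU_\zeta(s)},\qquad U_\zeta(s)=V(s)-\frac1N\sum_{z\in\zeta}\log|s-z|.$$
For $r>0$, write $U_\zeta=U^r_\zeta+Q_\zeta$, where
$$Q_\zeta(s)=\frac1N\sum_{z\in\zeta}\log_+\frac r{|s-z|}.$$
The function $Q_\zeta$ is non-negative, and it is convex on every interval that avoids $\zeta$. The interaction kernel in $U_\zeta^r$ is $1/r$-Lipschitz.

Choose $r$ small, then $\varepsilon$ small, then $N$ large. Every $\lambda\in\mathcal G$ then lies in $[-N,N]$. Moreover $|U^r_\zeta-U|\le\delta$ on $[-N,N]$ whenever $\zeta\subset[-N,N]$ differs from such a $\lambda$ by at most three points. Since $\int Q_\lambda=2r$, the set $I_\lambda=\{y\in I:Q_\lambda(y)\le\delta\}$ has measure at least $|I|/2$.

Fix $y\in I_\lambda$ and $x\in\lambda\cap J$, and put $\omega=\lambda+y$. For consecutive points $a<b$ of $\omega$ between $x$ and $y$ inclusive, put $\zeta=\omega-a-b$. Then
$$g(\omega-a)-g(\omega-b)=\int_a^b\partial_sg(\zeta+s)\,ds.$$
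Telescoping and Cauchy–Schwarz give
$$\big(g(\lambda-x+y)-g(\lambda)\big)^2\le2N\sum_{(a,b)}\int_a^b|\partial_sg(\zeta+s)|^2ds. \tag{14}$$

Computing $w(\omega)$ in two ways gives
$$\frac{w(\lambda)}{w(\zeta+s)}=(b-a)^\beta\exp\Big(\beta N\big[U_\lambda(y)+U_\zeta(s)-U_\zeta(a)-U_\zeta(b)\big]\Big).$$
By convexity and non-negativity, $Q_\zeta(s)\le Q_\zeta(a)+Q_\zeta(b)$. The bracket is therefore at most $\Theta+5\delta$.

Multiply (14) by $w(\lambda)$, sum over $x$, and integrate. Integration over $(\lambda,y)$ is integration over $\omega$ followed by a sum over $y\in\omega$. The sums over $x$ and $y$ cost a factor at most $(N+1)^2$. Integration over $\omega$ with a marked pair $(a,b)$ is integration over $(\zeta,a,b)$, and the variables $a,b$ contribute at most $(2N)^2$. Finally,
$$\int d\zeta\int ds\,|\partial_sg(\zeta+s)|^2w(\zeta+s)=\int_{\Delta_N}|\nabla g|^2w.$$
The polynomial factors are absorbed by $e^{\beta N\delta}$. This proves (12).

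For (13), start from
$$g(\lambda)^2\le2g(\lambda-x+y)^2+2\big(g(\lambda-x+y)-g(\lambda)\big)^2.$$
Sum over $x\in\lambda\cap E$, average over $y\in I_\lambda$, and integrate. The second term is bounded by (12). For the first,
$$U_{\lambda-x}(y)-U_{\lambda-x}(x)\le U(y)-U(x)+3\delta\le-\delta,$$
so $w(\lambda)\le e^{-\beta N\delta}w(\lambda-x+y)$. Exchanging $x$ and $y$ bounds its contribution by $CN^2e^{-\beta N\delta}\|g\|^2$. ∎

**Proposition 6.2.** Let $\tau>0$, and let $\mathcal K$ be a $d_W$-compact set of probability measures disjoint from $S_\tau$. There is $\tau'<\tau$ such that, uniformly in $g$,
$$\int_{\{\mu^\lambda\in\mathcal K\}}g^2\,d\Pi\le o(1)\|g\|^2+e^{\beta N\tau'}\mathcal E(g).$$

*Proof.* It suffices to treat a neighbourhood of each $\mu\in\mathcal K$. If $\mu$ is not stationary, some $|A_\psi|$ is bounded away from zero near $\mu$, and (4) applies.

Otherwise there are $x\in\operatorname{supp}\mu$ and $y$ such that $U_\mu(y)<U_\mu(x)$, and $U_\mu\le U_\mu(x)+m$ between them for some $m<\tau$. Move $y$ towards $x$ so that $U_\mu(y)=U_\mu(x)-\alpha$ is the minimum of $U_\mu$ on the segment, with $\alpha>0$ and $m+\alpha<\tau$.

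Let $J$ be slightly larger than the segment. Let $I$ and $E$ be small intervals around $y$ and $x$. Then $\Theta$ exceeds $m+\alpha$ by as little as we wish. Every configuration close to $\mu$ has a particle in $E$. Apply (13) with $\delta$ small. ∎

## 7. Proofs of Theorem 2 and Theorem 1(c)

Put $T_\tau=Ne^{\beta N\tau}$ and $X^N(\tau)=\mu^N_{T_\tau}$. By Corollary 2.4, all particles stay in some interval $[-R',R']$ up to time $T_{K+1}$ w.h.p.

**Tightness and stability.** Fix a small $\varepsilon>0$. Apply Proposition 5.2 with $2\varepsilon$, and take a finite cover of the compact set (8). We obtain $h\in(0,\varepsilon)$ with the following property, uniformly over $(\tau,\nu)\in\mathcal S_K$:
$$d_K(\mu_0^N,\nu)\le\varepsilon\quad\Longrightarrow\quad\sup_{t\le T_{\tau+h}}d_K(\mu_t^N,\nu)\le11\varepsilon\ \text{ w.h.p.} \tag{15}$$
Choose $\eta\in(0,\varepsilon)$ so that $d_W(\mu,\nu)<\eta$ implies $d_K(\mu,\nu)\le\varepsilon$ for all stationary $\nu$.

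By Theorem 1(b), there is $t_0$ such that $d_W(\mu_t,\mu_\infty)<\eta/2$ for $t\ge t_0$. Use the law of large numbers on $[0,t_0]$, and then (15) from time $t_0$. W.h.p., $\mu^N_t$ stays within $11\varepsilon$ of $\mu_\infty$ on $[t_0,T_h]$. Since $\varepsilon$ is arbitrary, this proves the first limit in Theorem 2.

Now let $\sigma=jh\le K$ with $j\ge1$. Let $\mathcal K$ be the set of probability measures on $[-R',R']$ at $d_W$-distance at least $\eta$ from $S_\sigma$. Proposition 6.2 and (5) give, for some $\sigma'<\sigma$,
$$\frac2{T_\sigma}\int_{T_\sigma/2}^{T_\sigma}\mathbb P(\mu_t^N\in\mathcal K)\,dt\le o(1)+CN^2e^{\beta N(\sigma'-\sigma)}\to0.$$
So at some deterministic time in $[T_\sigma/2,T_\sigma]$, the empirical measure is within $\varepsilon$ of $S_\sigma$ w.h.p. Apply (15) from that time.

Thus w.h.p., on each interval $[jh,(j+1)h]$, the path $X^N$ stays within $11\varepsilon$ of a single element of $S_{jh}$. Hence $X^N$ is tight in the space of continuous measure-valued paths on $[0,K]$. Every subsequential limit $X$ almost surely satisfies $X(0)=\mu_\infty$ and, by (8), $X(\tau)\in S_\tau$ for all $\tau$.

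By Skorokhod's representation we may assume almost sure convergence along the subsequence. It is uniform in $d_K$, by Lemma 3.1.

**The flow rule.** Fix rationals $p<q$. By the Lindelöf property, the pairs $(\tau,\nu)$ satisfying the hypothesis of Lemma 5.1 are covered by countably many sets
$$\{|\tau-\tau_i|<h_i,\ d_K(\nu,\nu_i)<\varepsilon_i\},$$
where $\varepsilon_i,h_i$ are the constants of that lemma for $(\tau_i,\nu_i)$.

For rationals $0\le\sigma<\sigma'<\min\{K,\tau_i+h_i\}$, apply the lemma from time $T_\sigma$. The event
$$\sup_{[\sigma,\sigma']}d_K(X^N,\nu_i)<\varepsilon_i,\qquad F_{X^N(\sigma')}(q)<F_{X^N(\sigma)}(p)$$
has probability tending to zero. Both inequalities are strict, so almost surely none of these countably many events occurs for $X$.

Now suppose $(\tau,X(\tau))$ satisfies the hypothesis of Lemma 5.1. Letting $\sigma\downarrow\tau$ and using continuity gives
$$F_{X(\sigma')}(q)\ge F_{X(\tau)}(p)=F_{X(\tau)}(q)$$
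for all $\sigma'>\tau$ close to $\tau$. For arbitrary $p<q$, use a slightly smaller rational interval. The other half of the rule follows by reflection.

So $X$ is a slow flow on $[0,K]$. By Proposition 4.2 it is deterministic and does not depend on the subsequence. This proves the second limit. Taking $\mu_0$ stationary proves existence of a slow flow from every stationary measure. Proposition 4.2 and Corollary 4.3 give the remaining assertions of Theorem 2. ∎

**Proposition 7.1.** If $0\le\tau<\tau_*$, then $S_\tau\ne\{\mu_V\}$, and $t_{\rm mix}\ge e^{\beta N\tau}$ for large $N$.

*Proof.* Let $U=U_{\mu_V}$. Choose $a<s<b$ with $U(s)>\max\{U(a),U(b)\}+\tau$. Moving $a$ and $b$ towards $s$, we may assume $U>\min U$ on $[a,b]$. Then $[a,b]$ misses $\operatorname{supp}\mu_V$.

Apply Lemma 5.1 on $[a,s]$ and its mirror image on $[s,b]$, with $\nu=\mu_V$. Let $\varepsilon$ be small enough for both. Take
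$$\mu_0=(1-\eta)\mu_V+\eta\delta_z,\qquad\eta=\varepsilon/10,$$
where $z\notin[a,b]$ is chosen so that $F_{\mu_0}(s)\ne F_{\mu_V}(s)$. Approximate $\mu_0$ by configurations with no particle in $[a,b]$.

By Proposition 5.2, w.h.p. the system stays within $\varepsilon$ of $\mu_V$ up to time $T_\tau$. By Lemma 5.1, w.h.p. no particle crosses $s$ during this time. Hence $F_{\nu_\tau}(s)=F_{\mu_0}(s)$, and $\nu_\tau\ne\mu_V$.

Under $\Pi$, $F_{\mu^\lambda}(s)$ converges in probability to $F_{\mu_V}(s)$. So the total variation distance to $\Pi$ at time $T_\tau$ tends to one. ∎

Theorem 1(c) follows from Theorem 1(b), together with Corollary 4.3 and Proposition 7.1 at $\tau=0$.

## 8. Proof of Theorem 3

Add a constant to $V$ so that $U=U_{\mu_V}$ has minimum $0$, and let $Z=\{U=0\}$. Since $U\ge0$,
$$U(s)-U(a)-U(b)\le\tau_*\qquad(a\le s\le b).$$

Fix $\delta>0$. Choose $y_-<\min Z$, $y_+>\max Z$ and $\ell>0$ such that $U\le\delta$ on $I_-=[y_--\ell,y_-]$ and on $I_+=[y_+,y_++\ell]$. Lemma 6.1 applies to $\mu_V$, $J=\mathbb R$ and $I=I_\pm$, with $\Theta\le\tau_*+\delta$. Choose $\varepsilon>0$ so small that
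$$\mathcal B=\{\lambda\subset[y_-,y_+]:d_K(\mu^\lambda,\mu_V)\le\varepsilon\}$$
is contained in both resulting sets $\mathcal G$.

The condition on $d_K$ says that $\frac iN-\varepsilon\le F_{\mu_V}(\lambda_i)\le\frac{i-1}N+\varepsilon$ for all $i$. Hence
$$\mathcal B=\Delta_N\cap\prod_i[a_i,b_i],\qquad\text{with }(a_i)\text{ and }(b_i)\text{ non-decreasing.} \tag{16}$$

**Step 1: localization.** For large $N$ and all $g$,
$$\int_{\mathcal B^c}g^2\,d\Pi\le\tfrac1{100}\|g\|^2+e^{\beta N(\tau_*+9\delta)}\mathcal E(g). \tag{17}$$
To prove this, take $C'$ large and $\eta$ small, and cover $\mathcal B^c$ by three sets.

- On $\{m_2>C'\}$, use (3).
- On $\{m_2\le C',\ d_W(\mu^\lambda,\mu_V)\ge\eta\}$, use Proposition 6.2. The corresponding set of measures is $d_W$-compact, and it misses $S_{\tau_*+\delta}=\{\mu_V\}$.
- On $\{d_W(\mu^\lambda,\mu_V)<\eta,\ \lambda\not\subset[y_-,y_+]\}$, use (13) with $E=\mathbb R\setminus[y_-,y_+]$. Since $\inf_EU>0$, it applies with a small interval $I$ around a point of $Z$ and a smaller value of $\delta$.

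Taking $g=1$ in (17) gives $\Pi(\mathcal B)\ge0.99$.

**Claim.** For large $N$, every monotone Lipschitz $g\ge0$ with $\Pi(g>0)\le\frac12$ satisfies
$$\|g\|^2\le e^{\beta N(\tau_*+10\delta)}\mathcal E(g). \tag{18}$$

By reflection we may take $g$ increasing. Suppose that $\|g\|=1$ and that (18) fails. Then $\int_{\mathcal B}g^2\,d\Pi\ge0.98$ by (17).

Write $\mathbb E_{\mathcal B}$, $\operatorname{Cov}_{\mathcal B}$ and $\|\cdot\|_{\mathcal B}$ for expectation, covariance and $L^2$ norm under $\Pi(\cdot\mid\mathcal B)$. This measure satisfies the FKG condition of (F4), by (16) and because $u\mapsto u_+^\beta$ is log-concave. Put $\Sigma=\sum_i\lambda_i$.

**Step 2: $g^2$ is correlated with $\Sigma$.** Let $u=P_1\mathbf 1_{\{g>0\}}$. For the stationary process,
$$\int g^2(1-u)\,d\Pi\le\mathbb E\big(g(\lambda(0))-g(\lambda(1))\big)^2\le2\mathcal E(g)=o(1).$$
Also $\mathbb E_{\mathcal B}u\le0.51$. It follows that $\operatorname{Cov}_{\mathcal B}(g^2,u)\ge\frac14$.

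By (F3), the function $C\sqrt N\,\Sigma-u$ is increasing. FKG therefore gives $\operatorname{Cov}_{\mathcal B}(g^2,\Sigma)\ge cN^{-1/2}$.

On $\mathcal B$, the function $e^{\Sigma/N}$ is bounded above and below by positive constants, and $e^{\Sigma/N}-c\Sigma/N$ is increasing for small $c>0$. Let $\Pi'$ be the probability measure proportional to $e^{\Sigma/N}\mathbf 1_{\mathcal B}\,\Pi$. A second application of FKG gives
$$\int g^2\,d\Pi'-\mathbb E_{\mathcal B}g^2\ge cN^{-3/2}. \tag{19}$$

**Step 3: the tilt is weaker than a shift by one index.** Let $\lambda\sim\Pi(\cdot\mid\mathcal B)$ and $\lambda'\sim\Pi'$. We show that $(\lambda_2,\dots,\lambda_N)$ stochastically dominates $(\lambda_1',\dots,\lambda'_{N-1})$.

Condition on $\lambda_1=v$ and $\lambda_N'=v'$. Both conditional densities on $\Delta_{N-1}$ are proportional to $w$ times a product of one-particle factors. These factors are, respectively,
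$$\phi_i(x)=(x-v)_+^\beta\,\mathbf 1_{[a_{i+1},b_{i+1}]}(x),\qquad \hat\phi_i(x)=e^{x/N}(v'-x)_+^\beta\,\mathbf 1_{[a_i,b_i]}(x).$$
By (F4), it suffices to check that $\phi_i(y)\hat\phi_i(x)\ge\phi_i(x)\hat\phi_i(y)$ for $x<y$. If the right side is positive, the indicators on the left equal one, by (16). The inequality then follows for large $N$ from $v'-x\ge v'-y$ and
$$\Big(\frac{y-v}{x-v}\Big)^\beta\ge e^{\beta(y-x)/(y_+-y_-)}\ge e^{(y-x)/N}.$$

Put $\mathsf S\lambda=(\lambda_2,\dots,\lambda_N,y_+)$. Since $\lambda'_N\le y_+$, the domination gives $\int g^2d\Pi'\le\|g\circ\mathsf S\|_{\mathcal B}^2$. With (19) and $\|g\|_{\mathcal B}\le2$, this yields
$$\|g\circ\mathsf S-g\|_{\mathcal B}\ge cN^{-3/2}. \tag{20}$$

**Step 4: the shift is the move of one particle.** For $\lambda\in\mathcal B$ and $y\in I_+$, monotonicity gives
$$0\le g(\mathsf S\lambda)-g(\lambda)\le g(\lambda-\lambda_1+y)-g(\lambda).$$
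Square, average over $y\in I_\lambda$, and apply (12):
$$\|g\circ\mathsf S-g\|_{\mathcal B}^2\le Ce^{\beta N(\tau_*+7\delta)}\mathcal E(g)\le Ce^{-3\beta N\delta}.$$
This contradicts (20) and proves the claim.

**Step 5: conclusion.** Let $f$ be increasing and Lipschitz, with median $m$. Applying (18) to $(f-m)_+$ and $(m-f)_+$ gives
$$\operatorname{Var}_\Pi f\le\gamma^{-1}\mathcal E(f),\qquad\gamma=e^{-\beta N(\tau_*+10\delta)}.$$
The semigroup preserves increasing Lipschitz functions, so $\operatorname{Var}P_tf\le e^{-2\gamma t}\operatorname{Var}f$. Thus $f-\int f\,d\Pi$ lies in the spectral subspace of $-\mathcal L$ for $[\gamma,\infty)$.

Every function in $C_c^\infty(\Delta_N)$ is a difference of two increasing Lipschitz functions: add and subtract a large multiple of $\Sigma$. By density, for large $N$,
$$\gamma_N\ge e^{-\beta N(\tau_*+10\delta)}.$$

By (5), $\|f_{1+t}-1\|\le e^{CN^2-\gamma_Nt}$. Hence
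$$t_{\rm mix}\le1+CN^2/\gamma_N. \tag{21}$$
Since $\delta$ is arbitrary, both upper bounds in Theorem 3 follow.

If $\tau_*>0$, Proposition 7.1 and (21) give both lower bounds.

If $\tau_*=0$, then $t_{\rm mix}\ge1$ by definition. For the gap, take $\Phi=\int\varphi\,d\mu^\lambda$, where $\varphi'\in C_c^\infty$ equals one on $\operatorname{supp}\mu_V$. Then $\|\mathcal L\Phi\|\le C$ and $\mathcal E(\Phi)\ge cN^{-2}$. So $\gamma_N\le\|\mathcal L\Phi\|^2/\mathcal E(\Phi)\le CN^2$. ∎
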